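\documentclass{amsart}
\usepackage{amsmath,amssymb}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cL{\mathcal{L}}
\def\fm{\mathfrak{m}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Classification of Alt-Phillips cones]{Classification of minimizing cones in the Alt-Phillips problem for exponents close to one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the minimizing cones of the Alt-Phillips functional in every dimension $d$, when the exponent $\gamma<1$ is close to $1$.

Up to rotations there are exactly $d(d-1)/2$ of them: the flat cone, the radial cones in at least three variables, and one cone with $O(k)\times O(j)$ symmetry for each $k\ge2$, $j\ge1$ with $k+j\le d$. The last family has contact sets of positive density. This density is a power of $1-\gamma$ when $k\ge3$, and is exponentially small when $k=2$.
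\end{abstract}
\maketitle

\section{Introduction}

For $\gamma\in[0,2)$, the \textit{Alt-Phillips functional} \cite{P,AP} acts on non-negative functions by
\begin{equation}\label{AP}
\mathcal E_\gamma(u;\Omega)=\int_\Omega\frac{|\nabla u|^2}{2}+u^\gamma\chi_{\{u>0\}}.
\end{equation}
Blow-ups of a minimizer at free boundary points are \textit{minimizing cones} \cite{W}. These are the non-zero global minimizers that are homogeneous of degree $\beta=2/(2-\gamma)$. To describe the singularities of the free boundary, one has to know these cones.

For $\gamma=1$, the obstacle problem, Caffarelli \cite{C} found all of them: the half-space solutions and a continuum of quadratic polynomials. For $\gamma=0$, minimizing cones are flat up to dimension six \cite{CJK,JS,O}, and there is a singular one in dimension seven \cite{DJ}. Beyond that point no classification is available.

For $\gamma\in(0,1)$, minimizing cones are flat in the plane \cite{AP}, and also in $\R^3$ if $\gamma\le2/3$ \cite{F}. The first singular examples are due to Savin and Yu \cite{SY1}. For $\gamma$ close to $1$, they proved that the radial cone minimizes in dimensions $d\ge3$, and they built an axially symmetric minimizing cone with a contact set of positive density in dimensions $d\ge4$. Carducci and Tortone \cite{CT} later found the exact range in which the radial cone minimizes. In \cite{SY2}, Savin and Yu showed that the only polynomials arising as limits of cones, as $\gamma\to1$, are $|x|^2/(2k)$ with $x\in\R^k$. This points to rigidity, but it leaves open which cones lie near these limits.

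\medskip
Our main result answers this question in all dimensions.

\begin{thm}\label{Main}
For each $d\ge3$ there is $\gamma_d<1$ such that, for $\gamma\in(\gamma_d,1)$, the minimizing cones of \eqref{AP} in $\R^d$ are, up to rotations, exactly the following:
\begin{enumerate}
\item the flat cone $c\,(x_1)_+^\beta$;
\item the radial cones $c_k|x|^\beta$ in the variable $x\in\R^k$, for $3\le k\le d$;
\item the cones $u_{k,j}$ of Theorem \ref{Main2}, for $k\ge2$, $j\ge1$ and $k+j\le d$.
\end{enumerate}
Cones in fewer than $d$ variables are extended trivially. In total there are $d(d-1)/2$ cones.
\end{thm}

\begin{thm}\label{Main2}
Let $k\ge2$ and $j\ge1$. For $\gamma<1$ close to $1$, there is a minimizing cone $u_{k,j}(x,y')$ in $\R^k\times\R^j$ that depends only on $|x|$ and $|y'|$. Its contact set is $\{|x|\le\theta\,|(x,y')|\}$, where
$$
\theta\sim(1-\gamma)^{\frac1{k-2}}\ \text{ if }k\ge3,\qquad \theta\sim\exp\Big(-\frac{\pi}{4\sqrt{1-\gamma}}\Big)\ \text{ if }k=2.
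$$
\end{thm}

Here $\sim$ means equality up to factors bounded independently of $\gamma$.

\begin{rem}
The cones $u_{k,1}$ with $k\ge3$ are those of \cite{SY1}. The proof of Theorem \ref{Main} is by compactness, and it gives no explicit value of $\gamma_d$.
\end{rem}

The set of blow-ups at a point is connected, while the list in Theorem \ref{Main} consists of finitely many disjoint compact orbits. This gives

\begin{cor}
For $\gamma\in(\gamma_d,1)$, all blow-ups of a minimizer at a given free boundary point are rotations of one cone from Theorem \ref{Main}.
\end{cor}

We obtain Theorem \ref{Main} from two successive blow-ups, in the spirit of the finer analysis of the obstacle problem \cite{FS}. The first compares a cone with a radial cone. The normalized difference converges to a harmonic quadratic polynomial, and the contact set is a thin tube whose radius is determined by this polynomial. Balancing the volume of the tube against the nonlinearity gives an equation for a symmetric matrix, whose solutions are multiples of projections. The second blow-up compares the cone with $u_{k,j}$ and shows that they coincide.

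The case $k=2$ is the delicate one, since the radial cone in two variables is unstable at all scales. For this case we identify the parts of the flux that have a sign, and we estimate only the rest.

\medskip
This paper is \textbf{structured as follows}. Section \ref{SPre} contains preliminaries, and Section \ref{SLim} identifies the limits of cones as $\gamma\to1$. In Section \ref{SCon} we construct the cones $u_{k,j}$. In Section \ref{SCom} we prove comparison estimates and deduce their minimality. The two blow-ups are carried out in Sections \ref{SOne} and \ref{STwo}. Two computations are left to the appendices.

\section{Preliminaries}\label{SPre}

We argue along a sequence $\gamma\nearrow1$ and pass to subsequences without comment. Constants $c,C$ do not depend on $\gamma$. We set
$$
\eps=2-\beta,\qquad\omega=\sqrt{\eps(2-\eps)},\qquad L=|\log\eps|.
$$
Given $k\ge2$ and $j\ge1$, we write $X=(x,y)\in\R^k\times\R^{d-k}$ and $y=(y',y'')$ with $y'\in\R^j$, and
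$$
\rho=|x|,\qquad\sigma=|y'|,\qquad r=\sqrt{\rho^2+\sigma^2},\qquad\xi=\log(\rho/r).
$$
We call $\{\rho=0\}$ the \textit{axis} and $\{r=0\}$ the \textit{spine}. Note that
\begin{equation}\label{xi}
|\nabla\xi|^2=\xi_\rho/\rho=\rho^{-2}-r^{-2},\qquad\Delta\xi=(k-2)|\nabla\xi|^2-j/r^2,\qquad\nabla\xi\cdot\nabla r=0.
\end{equation}
Estimates for homogeneous functions are stated on the unit sphere, and $\|\cdot\|$ is the $L^2$ norm there.

\subsection{The transformed equation}
Let $u$ be a minimizing cone and $W(u)=u^\gamma$. By \cite{P,AP}, $\Delta u=W'(u)\chi_{\{u>0\}}$, and $w=\beta u^{1/\beta}/\sqrt2$ is Lipschitz. With $s=2-2\eps$ and $Q=(1-|\nabla w|^2)/2$, we have in $\{w>0\}$
\begin{equation}\label{Boch}
w\Delta w=sQ,\qquad\Delta Q+\frac sw\nabla w\cdot\nabla Q=-|D^2w|^2+s\frac{|\nabla w|^2}{w^2}Q.
\end{equation}
The Modica bound $Q\ge0$ holds (compare \cite{M}). Otherwise, rescale so that $w=1$ at points where $Q$ approaches its infimum. In the limit $Q$ has a negative interior minimum, contradicting \eqref{Boch}.

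As in \cite{SY1}, we work with a $2$-homogeneous function, $v=w^2/(2-2\eps)$. Let $K_v=\{v=0\}$, and let $h(v)=|\nabla v|^2/(2v)$, extended by $0$ on $K_v$. Then
\begin{equation}\label{Eq}
\Delta v=\chi_{\{v>0\}}+\eps h(v),\qquad0\le h(v)\le\frac1{1-\eps}.
\end{equation}
The radial cone in $k$ variables becomes $P=\rho^2/(2(k-\eps))$. We also have
\begin{equation}\label{Wpp}
-W''(u)=\eps/(2v).
\end{equation}
Since $W''$ is increasing, comparing $u$ with $u+\phi$ for a compactly supported Lipschitz $\phi\ge0$ gives
\begin{equation}\label{Min}
\int_{\{u>0\}}-W''(u+\phi)\phi^2\le\int|\nabla\phi|^2+2\int_{K_v}W(\phi).
\end{equation}

\subsection{Differences of solutions}
Let $V$ be another solution of the equation in \eqref{Eq}, with $h(V)\le2$, and let $D=v-V$. From the identity $V(h(v)-h(V))=-h(v)D+\frac12\nabla(v+V)\cdot\nabla D$, and the same with $v$ and $V$ exchanged, we get
\begin{equation}\label{hdiff}
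|h(v)-h(V)|\le C\Big(\frac{|D|}{V+|D|}+\frac{|\nabla D|}{\sqrt{V+|D|}}\Big).
\end{equation}
More precisely, where $g=D_-$ and $g=D_+$ are positive, they satisfy respectively
\begin{align}
\Delta g&\ge\chi_{K_v}-\eps\Big(\frac{g}{(1-\eps)V}+\frac{2|\nabla g|}{\sqrt V}\Big),\label{Low}\\
\Delta g&\ge\chi_{K_V}-\eps\Big(\frac{h(V)g}{V+g}+\frac{2|\nabla g|}{\sqrt{V+g}}\Big)\chi_{\{V>0\}}.\label{Up}
\end{align}
Inequality \eqref{Up} uses no bound on $h(v)$. On a ball of radius comparable to $\rho$ where $v>0$ and $V\ge cP$, \eqref{hdiff} gives the usual \textit{interior estimate}: on the concentric half ball, $|D|+\rho|\nabla D|$ is bounded by $C$ times the mean of $|D|$ over the full ball.

We denote the linearization of $h$ at $P$, and the remainder, by
$$
\cL D=2D_\rho/\rho-2D/\rho^2,\qquad\cR=h(v)-h(V)-\cL D.
$$
Let $N=|D|/\rho^2+|\nabla D|/\rho$. If $V=P$, then $\cR\ge0$ in $\{v>0\}$ by convexity, and
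\begin{equation}\label{Rem}
|\cR|\le C\min\{N,\ N^2,\ 1+|D|/\rho^2\}.
\end{equation}

The next lemma lets the term $\chi_{K_V}$ in \eqref{Up} absorb errors near the free boundary.

\begin{lem}\label{Trace}
For $p\ge1$, $t>0$ and $g\ge0$,
$$
\int_0^t\frac{g^{p+1}}{z^2+g}\,dz\le C_p\int_{-t/2}^tg^{p-1}(g')^2+C_p\int_{-t/2}^0g^p.
$$
\end{lem}
\begin{proof}
By scaling, take $t=1$. Let $g_0=g(0)$, $f=g^{(p+1)/2}$ and $\lambda=\min\{\sqrt{g_0},1/2\}$. Where $g\ge2g_0$, the integrand is at most $C(f-f(0))^2/z^2$, and Hardy's inequality applies. The remaining set contributes at most $Cg_0^p\lambda$. On $(-\lambda,0)$, either $g\ge g_0/2$, or $\int(f')^2\ge cg_0^{p+1}/\lambda\ge cg_0^p\lambda$.
\end{proof}

\subsection{Gaussian averages}
We write $\E$ for integration against the standard Gaussian measure. For homogeneous integrands this is a multiple of the integral over the sphere. For $2$-homogeneous functions, $\E[f_1\Delta f_2]=\E[f_2\Delta f_1]$. Hence, for every harmonic quadratic form $Z$,
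\begin{equation}\label{Iso}
\E[\chi_{K_v}Z]=\eps\,\E[h(v)Z].
\end{equation}

For a quadratic form $a(y)$, let $Y_a=a-\rho^2\,\E[a]/k$. We write $Y_I$ when $a=|y|^2$. Each harmonic quadratic form is a sum $Y_0(x)+Y_a$ plus terms $x_iy_l$, where $Y_0$ is harmonic.

For a homogeneous measure $\nu$, the pairing $\nu(Z)$ and the total variation $|\nu|$ include the Gaussian weight. When such measures concentrate on the axis, we regard their limit as a measure in $y$, and we give its density with respect to the Gaussian measure.

\section{Limits of cones}\label{SLim}

The \textbf{main result} of this section is the following. Step 3 of its proof recovers the concentration theorem of \cite{SY2} by a different argument.

\begin{prop}\label{Limit}
Along a subsequence, either the cones $v$ are flat, or after rotations $v\to\rho^2/(2k)$ for some $k\ge2$.
\end{prop}

\begin{proof}
\textit{Step 1: Compactness.} By \eqref{Eq}, $v$ converges in $C^1_{\rm loc}$ to a homogeneous solution of the obstacle problem. The limit is not zero, since $2d\,v\ge\Delta v\ge1$ at a maximum point on the sphere. By \cite{C}, it is a half-space solution or a polynomial $p=\frac12X^TAX$ with $A\ge0$.

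\medskip
\textit{Step 2: The half-space limit.} Let $V=(x_1)_+^2/(2-2\eps)$ be the closest flat cone in $L^2$, and suppose $\mu=\|D\|>0$. Test \eqref{Low} and \eqref{Up} with $\zeta^2g$, where the cut-off $\zeta$ does not depend on $x_1$ for $|x_1|\le1$. Lemma \ref{Trace} absorbs the terms with $\eps$, and gives
$$
\int_{B_2}|\nabla D|^2+\int_{B_2\cap K_V}v\le C\mu^2.
$$
So $D/\mu$ converges in $L^2$ to a $2$-homogeneous $H^1_{\rm loc}$ function of norm $1$, which vanishes in $\{x_1<0\}$ and is harmonic in $\{x_1>0\}$. It is a combination of the functions $(x_1)_+x_i$, $i>1$. These generate rotations of $V$, so the limit is orthogonal to them. This is a contradiction.

\medskip
\textit{Step 3: The polynomial limit.} Let $A$ be diagonal, with positive eigenvalues $A_1\ge\dots\ge A_k$. The sets $K_v$ accumulate only on $\ker A$. Taking $Z$ positive on $\ker A$ in \eqref{Iso} gives $\E[\chi_{K_v}]\le C\eps$. Taking $Z=x_i^2-x_l^2$ with $i,l\le k$ then shows that
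$$
\E[h(p)x_i^2]-\E[h(p)]=\E[x_i\partial_ih(p)]
$$
does not depend on $i\le k$. These numbers add up to zero, so each of them vanishes. But $x_1\partial_1h(p)=A_1x_1^2(A_1-h(p))/p\ge0$. Hence $h(p)\equiv A_1$, and $p=|x|^2/(2k)$.

\medskip
\textit{Step 4: The case $k=1$ does not occur.} In this step integrals are over the positive set on the sphere. Multiply the second equation in \eqref{Boch} by $w^{s+b}$, for $b\in\{\frac12,1\}$, and integrate by parts twice. Since $s+b>2$ and $Q$ is bounded, a cut-off in $w$ justifies this. We get
\begin{multline*}
\int w^{s+b}|D^2w|^2+bs\int w^{s+b-2}Q^2\\=(1-b)(s+b)\int w^{s+b-2}|\nabla w|^2Q+b(d+s+b-2)\int w^{s+b}Q.
\end{multline*}
Let $m=\int Q$, and suppose $m>0$. Now $w\to|x_1|$ uniformly, and $Q\to0$ locally uniformly in $\{x_1\ne0\}$. Hence $\int w^{s-1}Q^2=o(m)$. The choice $b=\frac12$ gives $\int w^{s+1/2}|D^2w|^2\le Cm$.

In each of the half-spaces $\{\pm x_1>0\}$, after subtracting a linear function, $w/\sqrt m$ is therefore bounded in $H^2_{\rm loc}$. As $Q/\sqrt m\to0$ in $L^2_{\rm loc}$, it converges strongly in $H^2_{\rm loc}$ to a harmonic function $\phi$. From $D^2w\nabla w=-\nabla Q$, we see that $D^2\phi$ does not depend on $x_1$. It is also homogeneous of degree $-1$ and smooth near $\pm e_1$, so it vanishes. Together with the bound for $b=\frac12$, this shows that $\int w^{s+1}|D^2w|^2=o(m)$.

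The choice $b=1$ now gives $\int w^{s+1}Q=o(m)$. Thus the measure $\nu=\chi_{K_v}+2\eps Q\chi_{\{v>0\}}$ concentrates on $\{x_1=0\}$, relative to its mass. But $(1-\eps)\Delta v=1-\nu$, so $\nu(x_1^2-|X|^2/d)=0$. This is a contradiction.

Hence $Q\equiv0$, $D^2w=0$, and $w=|x_1|$ after a rotation. This function violates \eqref{Min} with $\phi=\lambda\zeta$ and $\lambda\to0$, because $x_1^{-2}$ is not locally integrable.
\end{proof}

\section{Construction of the cones}\label{SCon}

We use two small scales $\theta_*,\mu_*$ and a convex function $G$. For $k\ge3$ they are given by
$$
(k-2)^2\frac{|\mathbb S^{k-1}|}{(2\pi)^{k/2}}\theta_*^{k-2}=2\eps,\qquad\mu_*=\frac{\theta_*^2}{2(k-2)},\qquad G(a)=\frac{2a_+^{k/2}-ka}{k-2}.
$$
For $k=2$, with an absolute constant $c_*$ fixed in Appendix \ref{AB}, they are
$$
\theta_*=c_*e^{-\pi/(2\omega)},\qquad\mu_*=\frac{\theta_*^2}{2\omega},\qquad G(a)=a\log a-a\quad(a\ge0).
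$$
In both cases
\begin{equation}\label{G}
aG'(a)=\tfrac k2(G(a)+a),\qquad G(a)-aG'(a)=-a_+^{k/2}.
\end{equation}
Let $a_j>0$ be the unique number with $\E[\sigma^2G'(a_j\sigma^2)]=0$.

\subsection{Profiles near the axis}
We call $\theta\to0$ \textit{admissible} if $\eps|\log\theta|\to0$ when $k\ge3$, and if $\omega|\log\theta|\le1.6$ when $k=2$. For fixed $y$, the set $\{\rho\le\theta r\}$ is a ball in $x$. We denote its radius by $t=\theta\sigma/\sqrt{1-\theta^2}$.

\begin{lem}\label{Profile}
For admissible $\theta$, the equation in \eqref{Eq} has a $2$-homogeneous solution $V_\theta(\rho,\sigma)$ in $\{\rho\le\sigma\}$, continuous in $\theta$, with contact set $\{\rho\le t\}$. It satisfies $V_\theta\sim(\rho-t)_+^2$ and $h(V_\theta)\le2$. Write $V_\theta-P=-t^2\Phi(\tau)$ with $\tau=\log(\rho/t)\ge0$, and put
$$
\Theta(\tau)=\frac1{2(k-2)}\ \text{ if }k\ge3,\qquad\Theta(\tau)=\frac{\sin\omega\tau}{2\omega}\ \text{ if }k=2.
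$$
\begin{enumerate}
\item[(a)] For bounded $\tau$, $V_\theta/t^2$ converges in $C^1$ to the radial solution of the obstacle problem with contact set $\overline{B_1}$. If $k=2$, this means $\Phi\to\frac14+\frac\tau2$.
\item[(b)] $|\Phi|+|\Phi'|\le C(1+\Theta)$.
\item[(c)] If $\tau\to\infty$ and $\rho/\sigma\to0$, then $\Phi=(1+o(1))\Theta$ and $\Phi'=o(\Theta)$.
\end{enumerate}
\end{lem}
The proof is in Appendix \ref{AA}.

\subsection{The flux identity}
The Gaussian adjoint of $\Delta-\eps\cL$, on $2$-homogeneous functions, is
$$
\mathcal T^*\Xi=\Delta\Xi+2\eps\big(\Xi_\rho/\rho+(k-1)\Xi/\rho^2-\Xi\big).
$$
For small $\kappa>0$ we use the cut-offs $\psi_\kappa=\Psi(\xi)$ given by
$$
\psi_\kappa=\big(1-(\kappa r/\rho)^{k-2}\big)_+\ \ (k\ge3),\qquad\psi_\kappa=(\rho/r)^{-\eps}\sin\big(\omega\log_+(\rho/\kappa r)\big)\ \ (k=2).
$$
For $k\ge3$ we also allow $\kappa=0$, that is, $\psi_0=1$. Let $\fm_\kappa$ be $|\nabla\psi_\kappa|$ times the surface measure on $\{\rho=\kappa r\}$.

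For a smooth $2$-homogeneous $Z$, we have $\mathcal T^*(Z\psi_\kappa)=Z\fm_\kappa+\cS_\kappa Z$, where $\cS_\kappa Z$ is a function. By \eqref{xi},
\begin{equation}\label{S}
\cS_\kappa Z=\Psi\Delta Z+2\Psi'\nabla Z\cdot\nabla\xi-j\Psi'Z/r^2+2\eps\,\mathcal O.
\end{equation}
Here $\mathcal O=(Z\psi_\kappa)_\rho/\rho+((k-1)\rho^{-2}-1)Z\Psi$ if $k\ge3$. If $k=2$, then $\Psi''+2\eps\Psi'+2\eps\Psi=0$ where $\Psi>0$, and $\mathcal O=\Psi(Z_\rho/\rho+Z/r^2-Z)$.

Suppose that $\psi_\kappa=0$ a.e.\ on $K_V$. Testing $\Delta D-\eps\cL D=\chi_{K_V}-\chi_{K_v}+\eps\cR$ gives the \textit{flux identity}
\begin{equation}\label{Flux}
\E[D\,\cS_\kappa Z]+\nu_\kappa(Z)=\eps\,\E[\cR Z\psi_\kappa],\qquad\nu_\kappa:=\psi_\kappa\chi_{K_v}+D\,\fm_\kappa.
\end{equation}

\begin{lem}\label{Expand}
Let $\kappa/\theta_*\to\kappa_0\in(0,\infty)$, or let $k\ge3$ and $\kappa=\kappa_0=0$. Let $Z=Z_0(x)+Y_b$ be a harmonic quadratic form. Then $\eps^{-1}\cS_\kappa Z$ converges a.e.\ to a function $\cS Z$. It is dominated by $C(1+|\xi|)/r^2$ if $k=2$, and by $C(r/\rho)^{k-2}r^{-2}+C\rho^{-2}$ if $k\ge3$. For $Y=Y_0(x)+Y_a$,
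$$
-\E[Y\cS Z]=\tfrac2k\Big(\E[G'(\kappa_0^2\sigma^2)ab]+\E[a]\E[b]\Big)+2\,\E[Y_0Z_0/\rho^2].
$$
\end{lem}
The proof is in Appendix \ref{AB}.

\subsection{Gluing}
\begin{prop}\label{Exist}
For $k\ge2$, $j\ge1$ and small $\eps$, the equation in \eqref{Eq} has a global $2$-homogeneous solution $V_{k,j}(\rho,\sigma)$ with contact set $\{\rho\le\theta r\}$, where $\theta^2/\theta_*^2\to a_j$. It equals $V_\theta$ for $\rho\le\sigma$. Moreover, $(V_{k,j}-P)/\mu_*\to-Y_{a_j\sigma^2}$ boundedly, and in $C^1$ away from the axis.
\end{prop}
\begin{proof}
We work in $\R^{k+j}$. Let $\theta^2=\lambda\theta_*^2$ with $\lambda\in[a_j/2,2a_j]$, and put $a=\lambda\sigma^2$. By Lemma \ref{Profile}, $(V_\theta-P)/\mu_*$ is bounded. Its limit is harmonic away from the axis and tends to $-a$ there, so it is $-Y_a$.

In $\{\rho\ge\sigma/(2d)\}$, the solutions near $P$ that are regular at $\sigma=0$ form a smooth one-parameter family. As $\eps\to0$, its tangent at $P$ tends to $Y_a$, which does not vanish on $\{\rho=\sigma/(2d)\}$. So one member has the same value as $V_\theta$ on this cone. Gluing the two gives a function $V$, which solves the equation up to a jump $J(\lambda)$ of the normal derivative. The function $J$ is continuous.

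Apply \eqref{Flux} to the pair $(V,P)$, with $\kappa=\theta$ and $Z=Y_{\sigma^2}$. The jump adds a non-zero multiple of $J$. By \eqref{Rem} and Lemma \ref{Profile}, $\E[|\cR|\psi_\theta]=o(\mu_*)$. The measure $\nu_\theta=-P\fm_\theta$, divided by $\frac2k\eps\mu_*$, converges to the density $-a^{k/2}$. Lemma \ref{Expand} and \eqref{G} then give
$$
\frac{cJ(\lambda)}{\eps\mu_*}\to\E[G(a)\sigma^2]+\E[a]\E[\sigma^2]=\frac{2(j+k)}k\E[aG'(a)],\qquad c\ne0,
$$
where we integrated by parts. The right-hand side changes sign at $\lambda=a_j$, so $J$ has a zero that tends to $a_j$.
\end{proof}

For both $V=V_\theta$ and $V=V_{k,j}$, Lemma \ref{Profile} gives, outside $K_V$,
\begin{equation}\label{Vest}
V\sim(\rho-t)^2,\qquad|V-P|+\rho|\nabla(V-P)|\le C(\theta r)^{3/2}\rho^{1/2}.
\end{equation}
We also have $|\nabla_yV_{k,j}|\le C\mu_*r$.

\section{Comparison estimates and minimality}\label{SCom}

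In this section $V$ is either $V_\theta$ or $V_{k,j}$. We first build positive supersolutions. They serve as barriers, and they also give Hardy inequalities, since $\int|\nabla\varphi|^2\ge\int(-\Delta\Gamma/\Gamma)\varphi^2$ whenever $\Gamma>0$.

\subsection{Supersolutions}
Let $\alpha=1/(2d)$, and put $\Gamma_F=F(\xi)(r+\rho)^{-\alpha}$.

\begin{lem}\label{Barrier}
There are $c_0,\delta_0>0$ with the following property. If $F>0$ and $F'\ge-c_0F$, then
$$
\frac{\Delta\Gamma_F}{\Gamma_F}\le\frac{F''+(k-2)F'}{F}|\nabla\xi|^2-\frac c{\rho r},\qquad\Big|\frac{\nabla\Gamma_F}{\Gamma_F}-\frac{F'}F\nabla\xi\Big|\le\frac Cr.
$$
The $2$-homogeneous function $\tilde\Gamma_F=|X|^{2+\alpha}\Gamma_F$ satisfies the same bounds in the tube $\mathcal N=\{\rho<\delta_0|X|\}$.
\end{lem}
\begin{proof}
Let $S=r+\rho$. Then $\Delta S\ge2/r+1/\rho$ and $|\nabla S|^2=2+2\rho/r$, so $S\Delta S-(1+\alpha)|\nabla S|^2\ge r/\rho$. Hence $\Delta S^{-\alpha}\le-\alpha S^{-\alpha}/(4\rho r)$. By \eqref{xi}, the remaining terms are $-\frac{F'}F(j/r^2+2\alpha\rho|\nabla\xi|^2/S)\le Cc_0/(\rho r)$. The factor $|X|^{2+\alpha}$ adds at most $C/|X|^2$.
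\end{proof}

Let $\tau=\xi-\log\theta$. For a large constant $C_1$, define
$$
F^-=(1-e^{-(k-2)\tau})^{3/4}e^{-C_1\eps\tau}\ \ (k\ge3),\qquad F^-=\sin\big(\tfrac32\omega\,\tau^{1-C_1\eps}\big)\ \ (k=2).
$$

\begin{lem}\label{LowBar}
In $\{\rho>\theta r\}$, the function $\Gamma=\Gamma_{F^-}$ satisfies
$$
\Delta\Gamma+\eps\Big(\frac{1.05\,\Gamma}V+\frac{2|\nabla\Gamma|}{\sqrt V}\Big)\le-\frac c{\rho r}\Gamma.
$$
The same holds for $\tilde\Gamma_{F^-}$ in $\mathcal N$, and also with $P$ in place of $V$.
\end{lem}
\begin{proof}
Write $F=F^-$ and $\mathcal A=-(F''+(k-2)F')/F$. By \eqref{Vest}, we can fix $T_0$ so that $\rho^2/V\le2k+0.05$ for $\tau\ge T_0$. For $\tau\le T_0$ we have $\rho^2/V\le C/\tau^2$, $|F'/F|\le C/\tau$ and $\mathcal A\ge cC_1\eps/\tau^2$. This suffices if $C_1$ is large.

Now let $\tau\ge T_0$. If $k\ge3$, then $\mathcal A\ge C_1\eps/2$ and $|F'/F|\le C$. If $k=2$, the argument of the sine is at most $2.4$. Hence $\mathcal A\ge4.4\eps$ and $|F'/F|\le C/T_0$, while $1.05\cdot4.05<4.3$. In both cases we conclude by Lemma \ref{Barrier}, since the error from replacing $|\nabla\xi|^2$ by $\rho^{-2}$ is $O(\eps/r^2)$.
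\end{proof}

\subsection{An energy inequality}
Set $\varpi=\Lambda=1$ if $k\ge3$. Set $\varpi=\omega$ and $\Lambda=1/(\omega L)$ if $k=2$.

\begin{lem}\label{Cacc}
Let $g\ge0$ be in $H^1$, and suppose that $g$ satisfies \eqref{Up} in $\{g>0\}$, or that it vanishes on $K_V$ and satisfies \eqref{Low} in $\{g>0\}$. Let $K=K_V$ in the first case and $K=K_v$ in the second. Let $\zeta$ be Lipschitz and independent of $x$ in $\{\rho\le2\Lambda t\}$, with $\zeta g$ compactly supported. If $k=2$, assume that
\begin{equation}\label{Cond}
\theta\ge\omega L^2\theta_*\,\rho/r\quad\text{on the support of }\zeta g.
\end{equation}
Then
$$
\int\varpi|\nabla(\zeta g)|^2+\int\frac{\zeta^2g^2}{\rho r}+\int_K\zeta^2g\le C\int g^2|\nabla\zeta|^2.
$$
\end{lem}
\begin{proof}
Test the inequality with $\zeta^2g$, and use $2\eps|\nabla g|g/\sqrt{U}\le\omega|\nabla g|^2+\eps\omega g^2/U$, with $U=V$ or $U=V+g$. For \eqref{Low}, the Hardy inequality from Lemma \ref{LowBar} absorbs the error with a fixed margin.

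For \eqref{Up}, we have to absorb $\eps\int(h(V)+\omega)\zeta^2g^2/(V+g)$ over $\{V>0\}$. In $\{t<\rho<2t\}$ we apply Lemma \ref{Trace} along rays in $x$. If $k\ge3$, Hardy's inequality in $\R^k$ handles $\{\rho>2t\}$, and the proof is complete.

Let $k=2$, and let $\bar g$ be the mean of $g$ over $B_t$ in a slice. Then $g^2/(\rho^2+g)\le4(g-\bar g)^2/\rho^2+2\bar g$. Hence, in each slice,
$$
\eps\int_{t<\rho<2\Lambda t}\frac{g^2}{V+g}\le C\eps L^2\int|\nabla_xg|^2+C\eps\Lambda^2\int_{B_t}g.
$$
Here $\eps L^2=o(\omega)$ and $\eps\Lambda^2=o(1)$.

In $\{\rho\ge\Lambda\theta r\}$, \eqref{Vest} gives $\eps(h(V)+\omega)/V\le\omega^2(1+C\omega)/\rho^2$. Take $F=\cos(\omega_+(\xi-\log\Lambda\theta)_+)$ with $\omega_+=\omega(1+C_2\omega)$. By \eqref{Cond}, on the support the argument of the cosine is at most $\frac\pi2-\omega(\log L-C)$. So $F'\ge-c_0F$, and Lemma \ref{Barrier} gives
$$
\int|\nabla\varphi|^2\ge\int\Big(\frac{\omega_+^2}{\rho^2}\chi_{\{\rho\ge\Lambda\theta r\}}+\frac c{\rho r}\Big)\varphi^2,\qquad\varphi=\zeta g.
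$$
For $C_2$ large, this absorbs the remaining error and leaves $\omega\int|\nabla\varphi|^2$.
\end{proof}

Exponential weights, as in Agmon's method \cite{A}, turn this into a local comparison principle. For $|y_0|=1$, let $\mathcal C_\lambda=\{\rho<\delta,\ |y-y_0|<\lambda\}$.

\begin{lem}\label{Tube}
Fix $\lambda>0$, and let $\delta\to0$. Suppose that $g=D_+$ or $g=D_-$ vanishes on $\{\rho=\delta,\ |y-y_0|<\lambda\}$. If $k=2$, assume \eqref{Cond} in $\mathcal C_\lambda$. Then
$$
\int_{\mathcal C_{\lambda/2}}\varpi|\nabla g|^2+\int_{\mathcal C_{\lambda/2}\cap K}g\le Ce^{-c/\sqrt\delta}\int_{\mathcal C_\lambda}g^2.
$$
\end{lem}
\begin{proof}
Extend $g$ by zero for $\rho>\delta$. In Lemma \ref{Cacc}, take $\zeta=\exp(c(\lambda-|y-y_0|)_+/\sqrt\delta)-1$ with $c$ small, and use $1/(\rho r)\ge c/\delta$.
\end{proof}

For such $g$, the Cauchy-Schwarz inequality along rays in $x$ also gives
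\begin{equation}\label{mtrace}
\int_{\mathcal C_{\lambda/2}}g\,d\fm_\kappa\le C\|\nabla g\|_{L^2(\mathcal C_{\lambda/2})}
\end{equation}
for all the values of $\kappa$ used below.

\subsection{Minimality}
\begin{proof}[Proof of Theorem \ref{Main2}]
Let $U=u_{k,j}$ be the function whose transform is $V=V_{k,j}$. Let $u$ minimize \eqref{AP} in $B_1$ with boundary data $U$, and let $v$ be its transform. Then $g=(v-V)_+\in H^1_0(B_1)$ satisfies \eqref{Up}. Lemma \ref{Cacc} with $\zeta=1$ gives $g=0$, that is, $u\le U$.

For $0\le z\le1$ we have $z^\gamma\ge1+\gamma(z-1)-(1-\gamma)(z-1)^2$. With the equation for $U$ and \eqref{Wpp}, this implies
$$
\mathcal E_\gamma(u;B_1)-\mathcal E_\gamma(U;B_1)\ge\frac12\int|\nabla(u-U)|^2-\frac12\int_{\{V>0\}}\frac{\eps}{\gamma V}(u-U)^2.
$$
The right-hand side is non-negative by the Hardy inequality from Lemma \ref{LowBar}. So $U$ is a minimizer. The size of $\theta$ follows from Proposition \ref{Exist}, as $\omega=\beta\sqrt{1-\gamma}$.
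\end{proof}

\subsection{Convergence up to a thin tube}
To use Lemma \ref{Tube}, we need convergence of the normalized differences close to the axis.

\begin{lem}\label{Rate}
Let $\mu=\|D\|>0$ and $L^{-3}\le\delta\le1$. Suppose that the interior estimate holds in $\{\rho\ge\delta/4\}$, and that
\begin{equation}\label{Weak}
|\E[D\Delta Z]|\le\eps^{1/4}\mu\|Z\|_{C^2}\quad\text{for all smooth $2$-homogeneous }Z.
\end{equation}
Then $D/\mu=-Y+o(1)$ uniformly in $\{\rho\ge\delta\}$, for a harmonic quadratic form $Y$.
\end{lem}
\begin{proof}
Let $D^\perp$ be the part of $D$ orthogonal to the harmonic quadratic forms. By \eqref{Weak}, its mollification at scale $\lambda$ is at most $C\eps^{1/4}\lambda^{-n}\mu$, with $n$ dimensional. By the interior estimate, it differs from $D^\perp$ by at most $C\lambda\delta^{-n}\mu$ in $\{\rho\ge\delta\}$. Take $\lambda$ to be a small power of $\eps$.
\end{proof}

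\section{The first blow-up}\label{SOne}

In this section $v\to\rho^2/(2k)$ with $k\ge2$. We choose coordinates so that $P$ is the closest rotation of the radial cone in $L^2$, and we set $D=v-P$ and $\mu=\|D\|$. For test functions and profiles we take $y'=y$, so that $\sigma=|y|$ and $r=|X|$. The \textbf{main result} is

\begin{prop}\label{First}
Either $k\ge3$ and $v=P$, or there is $1\le j\le d-k$ such that, after a rotation in $y$, $\|v-V_{k,j}\|=o(\mu_*)$.
\end{prop}

We briefly explain the \textbf{strategy}. We show that $D/\mu\to-Y$ in $L^2$, for a harmonic quadratic form $Y$. By the choice of $P$, it has no terms $x_iy_l$. We then show that $Y=Y_a$ and $\mu\sim\mu_*$. After replacing $a$ by the multiple for which $D/\mu_*\to-Y_a$, we derive the \textit{reduced equation}
\begin{equation}\label{Red}
\E[G(a)b]+\E[a]\E[b]=0\quad\text{for all quadratic forms $b$ vanishing on }\ker a,
\end{equation}
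with $a_+\not\equiv0$, and with $a\ge0$ if $k=2$. By the next lemma and Proposition \ref{Exist}, this proves Proposition \ref{First}.

\begin{lem}
Such a solution of \eqref{Red} is, after a rotation, $a=a_j|y'|^2$ with $y'\in\R^j$.
\end{lem}
\begin{proof}
Write $a=\sum_{i\le j}M_iy_i^2$ with $M_i\ne0$. Take $b=y_i^2$ and integrate by parts:
$$
\E[G(a)+a]+2M_i\,\E[G'(a)y_i^2]=0.
$$
Summing over $i$ and using \eqref{G}, we get $(j+k)\E[G(a)+a]=0$. Hence $\E[G'(a)y_i^2]=0$ for all $i\le j$.

Suppose $M_1>M_2$, and let $\tilde a$ be $a$ with $y_1$ and $y_2$ exchanged. Then
$$
0=\E[(G'(a)-G'(\tilde a))(y_1^2-y_2^2)].
$$
But $a-\tilde a=(M_1-M_2)(y_1^2-y_2^2)$, and $G'$ is non-decreasing and strictly increasing on $(0,\infty)$. So the right-hand side is positive. Therefore all the $M_i$ are equal, and they equal $a_j$.
\end{proof}

\subsection{The contact set}
Let $T=\frac12|\log\mu|$ and $\delta=L^{-3}+T^{-3}$.

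\begin{lem}\label{Hole}
Suppose that $D/\mu\to-Y_a$ in $L^2$, and uniformly in $\{\rho\ge\delta/2\}$. Suppose that $\mu\ge\eps^C$ if $k\ge3$, and that $\mu\ge\omega\theta_*^2/L$ if $k=2$. Define $\bar t$ by $\bar t(y)^2=\mu a_+(y)/\Theta(T)$.

Then, locally in $\{a>0\}$, the set $K_v$ agrees with $\{\rho\le\bar t\}$ up to a set of relative measure $o(1)$. If $k\ge3$, the two sets differ by $o(\mu^{k/2})$ along the whole axis.

If $k=2$, $\omega T\to\pi/2$, $\kappa\le C\bar t$ and $\omega\log(\bar t/\kappa)\to0$, then locally in $\{a>0\}$ the measure $\nu_\kappa$ has the asymptotic density
\begin{equation}\label{Dens}
2\eps\mu a\Big(\log\frac{\bar t}{\kappa\sigma}-\frac12\Big).
\end{equation}
\end{lem}
\begin{proof}
Let $|y_0|=1$, $a(y_0)>0$ and $\theta^\pm=(1\pm\eta)\bar t(y_0)$, for a small $\eta>0$. Note that $\log(\delta/\theta^\pm)=(1+o(1))T$. By Lemma \ref{Profile}(c), $V_{\theta^+}\le v\le V_{\theta^-}$ on $\{\rho=\delta\}$ near $y_0$. The lower bound on $\mu$ gives admissibility and \eqref{Cond}. So, by Lemma \ref{Tube}, near $y_0$,
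$$
\int_{K_v}V_{\theta^+}+\int_{K_{V_{\theta^-}}}v\le C_n(\eps+\mu)^n\mu^2\quad\text{for every }n.
$$
For large $n$, the right-hand side is $o(\bar t^{\,k+2})$.

The first integral shows that $K_v\cap\{\rho>(1+2\eta)\bar t\}$ has measure $o(\bar t^{\,k})$. Testing $\Delta v\ge\chi_{\{v>0\}}$ with a cut-off, the second shows the same for $\{v>0\}\cap\{\rho<(1-2\eta)\bar t\}$. If $k\ge3$ and $a(y_0)\le0$, we use only the lower bound for $v$, with $\theta^+=\eta\sqrt\mu$.

For the last statement, Lemma \ref{Tube} and \eqref{mtrace} place $\int v\,d\fm_\kappa$ between the same integrals for $V_{\theta^\pm}$, up to $\eps^n\mu$. By Lemma \ref{Profile}(a), the density of $\nu_\kappa$ is then $\omega(\frac12\bar t^2\log\frac{\bar t}{\kappa\sigma}-\frac14\bar t^2)$ to leading order. This is \eqref{Dens}.
\end{proof}

\subsection{The case $k\ge3$}
Assume $\mu>0$. By \eqref{Low} and \eqref{Up}, $\Delta|D|\ge-C\eps N$. Comparison in $\mathcal N$ with $\tilde\Gamma_F$, for $F=e^{-c_0\xi}$, gives $|D|\le C\mu\rho^{-c_0}$. Hence $K_v\subset\{\rho^{2+c_0}\le C\mu\}$.

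By the interior estimate, $|h(v)-h(P)|$ and $|\cR|$ are at most $C\mu\rho^{-2-c_0}$. With \eqref{Rem}, we get $\E|\cR|=o(\mu)$. Identity \eqref{Iso} with $Z=Y_I$ gives $\E[\chi_{K_v}]\le C\eps\mu$. So $\E|\Delta D|\le C\eps\mu$, Lemma \ref{Rate} applies, and $D/\mu\to-Y$ in $L^2$.

Let $\bar\nu=\lim\chi_{K_v}/(\frac2k\eps\mu)$, and apply \eqref{Flux} with $\kappa=0$. The choice $Z=Y_0$ gives $Y_0=0$. Hence $a\ne0$, and in particular $k<d$. The choice $Z=Y_b$ gives
\begin{equation}\label{k3}
\bar\nu(b)=\tfrac k{k-2}\E[ab]-\E[a]\E[b].
\end{equation}
Thus $\bar\nu(a)>0$, so $a_+\not\equiv0$. Also $c\eps\mu\le\E[\chi_{K_v}]\le C\mu^{k/(2+c_0)}$, so $\mu\ge\eps^C$.

Lemma \ref{Hole} now gives $\bar\nu=\frac2{k-2}a_+^{k/2}\lim(\mu/\mu_*)^{k/2-1}$. Since $\bar\nu$ is finite and non-zero, $\mu\sim\mu_*$, and \eqref{k3} becomes \eqref{Red}.

\subsection{The case $k=2$}
We will use the following observation twice.

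\begin{lem}\label{One}
Let $a\ne0$ and $\bar\nu\ge0$ satisfy $\bar\nu(b)=\E[ab]$ for all quadratic forms $b$. If $\bar\nu=\lambda a$ in $\{a>0\}$, with $\lambda\in[0,\infty]$, then $\lambda=1$.
\end{lem}
\begin{proof}
The choice $b=a$ gives $a_+\not\equiv0$ and $\E[a^2]\le\lambda\E[a_+^2]$. The choice $b=|y|^2$ gives $\lambda\E[a_+|y|^2]\le\E[a|y|^2]$.
\end{proof}

We also note the following. The distributional Laplacian of $Y_b\xi$ is its pointwise Laplacian, plus $2\pi b$ times the measure on the axis. Hence, for the pointwise Laplacian,
\begin{equation}\label{Log}
\E[Y_a\Delta(Y_b\xi)]=-\E[ab].
\end{equation}

\medskip
\textit{Step 1: Pointwise bounds.} Let $\hat\mu=\max\{\mu,\omega\theta_*^2/L\}$, and define $\hat\theta\to0$ by $\hat\theta^2|\log\hat\theta|=\hat\mu$. We have $D_-\le P$ everywhere, and $|D|\le C\mu$ outside $\mathcal N$. Comparison with the barrier of Lemma \ref{LowBar} gives
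\begin{equation}\label{LB}
D_-\le C\hat\theta^2\big(1+\log_+(\rho/\hat\theta)\big).
\end{equation}
In particular, $K_v\subset\{\rho\le C\hat\theta\}$.

Where $D>0$, we have both $\Delta D\ge\eps\cL D$ and $\Delta D\ge-\eps$. Let $t_1^2=\hat\mu+C_3\theta_*^2$ with $C_3$ large, and let $\tau=\xi-\log t_1$. Take $F=1+\eps(1-e^{2\tau})$ for $\tau\le0$, continued in a $C^1$ way by the solution of $F''-2\eps F'+2\eps F=0$. The first zero of $F$ is at $\tau=\pi/(2\omega)+O(1)$. Hence, with $\Delta_1=\log(t_1/\theta_*)$,
$$
F\sim\min\{1,\omega(\Delta_1+|\xi|)\},\qquad F'\ge-c_0F.
$$
Consider the maximum of $D/\tilde\Gamma_F$ in $\mathcal N$. By Lemma \ref{Barrier}, a positive interior maximum cannot lie in $\{\tau>0\}$, and one in $\{\tau\le0\}$ is at most $Ct_1^2$. So $D\le C(t_1^2+\mu/(\omega\Delta_1))F$. Together with \eqref{LB}, this gives
\begin{equation}\label{UB}
|D|\le CL\hat\mu(1+|\log\rho|),\qquad|D|\le A:=CL\hat\mu/\omega.
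\end{equation}

\medskip
\textit{Step 2: We have $\frac12\omega|\log\hat\mu|\to\pi/2$.} Otherwise $\hat\mu=\mu$ and $\lim\omega T<\pi/2$. Step 1 then gives $|D|\le C\mu$. Hence $|h(v)-h(P)|\le C\min\{1,\mu/\rho^2\}$, and $|\cR|\le C\mu^2/\rho^4$ for $\rho\ge\sqrt\mu$.

By \eqref{Iso}, $\E[\chi_{K_v}]$ and $\E|\Delta D|$ are at most $C\eps T\mu\le C\omega\mu$. So Lemma \ref{Rate} applies, and $D/\mu\to-Y$ in $L^2$. Moreover,
\begin{equation}\label{xblock}
\E[\chi_{K_v}\rho^2]=o(\eps\mu),\qquad\E[|\cR|\rho^2]=o(\mu).
\end{equation}
So \eqref{Iso} with $Z=Y_0$ gives $\E[Y_0\cL Y]=2\E[Y_0^2/\rho^2]=0$. Hence $Y=Y_a$.

Now test the equation with $Y_b\Psi(\xi)$. Here $\Psi=1$ for $\xi\le-T$, continued in a $C^1$ way by the solution of $\Psi''+2\eps\Psi'+2\eps\Psi=0$. We linearize $h$ only in $\{\xi>-T\}$, and all the resulting errors are $O(\eps\mu)$. We have
$$
\Psi'=-(1+o(1))\,\omega\sin\omega T+O(\eps(1+|\xi|)),\qquad\omega\sin\omega T\gg\eps.
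$$
So \eqref{S} and \eqref{Log} give
$$
\E[\chi_{K_v}Y_b]=\mu\,\omega\sin(\omega T)\big(\E[ab]+o(1)\big).
$$
By Lemma \ref{Hole}, the density of $\chi_{K_v}$ in $\{a>0\}$ is $\bar t^2/2=\mu\omega a/\sin\omega T$. This contradicts Lemma \ref{One}, with $\lambda=\lim\sin^{-2}\omega T>1$.

\medskip
\textit{Step 3: The remainder and the flux.} By Step 2, $\hat\theta^2\sim\omega\hat\mu$. Let
$$
\ell=10L+|\log(\hat\mu/\mu_*)|,\qquad\kappa_\pm=\theta_*e^{\pm\ell},\qquad I=\E[\chi_{\{\kappa_-<\rho/r<\kappa_+\}}|D|/\rho^2].
$$
Note that $\omega\ell\to0$. Let $\kappa\in[\kappa_-,\kappa_+]$. Then $|\Psi'|\le C\eps(\ell+|\xi|)$. In $\{\rho\le\kappa_+\}$ we have $\psi_\kappa\le C\omega\ell$ and $D_-\le C\omega\ell\hat\mu$.

We apply \eqref{Rem} in three regions. For $\rho\le C\hat\theta$ we use its last bound. Up to $\kappa_+/2$ we use the first bound and the interior estimate. Beyond that we use $|\cR|\le CA^2/\rho^4$. This gives
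$$
\E[|\cR|\psi_\kappa]\le C\omega\ell(I+\omega\hat\mu).
$$
By \eqref{Flux} with $Z=Y_I$, and the bound on $D_-$,
$$
\E[\psi_\kappa\chi_{K_v}]+\fm_\kappa(|D|)\le C\eps\ell\hat\mu+C\eps\omega\ell I.
$$
Integrating in $d\kappa/\kappa$, we get $\omega I\le C\eps\ell^2\hat\mu+C\eps\ell^2\omega I$. Since $\eps\ell^2\to0$, we conclude
\begin{equation}\label{Boot}
I\le C\omega\ell^2\hat\mu,\qquad|\nu_\kappa|\le C\eps\ell\hat\mu,\qquad\E[|\cR|\psi_\kappa]\le C\eps\ell^3\hat\mu.
\end{equation}

\medskip
\textit{Step 4: We have $\mu>\omega\theta_*^2/L$.} This is where we use minimality. If the claim fails, then $\ell\sim L$. By \eqref{LB} and \eqref{Boot}, $\E[\chi_{K_v}]=o(\eps\theta_*^2)$ and $I=o(\theta_*^2)$.

For a large constant $C_4$, let $\omega'=\omega(1-C_4\omega)$ and $\rho_0=e^{-\pi/(2\omega')}\sim\theta_*$. Let $\zeta(y)$ be a fixed cut-off supported in $\{2<|y|<3\}$. In \eqref{Min} we take
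$$
\phi=\rho_0^2\cos\big(\omega'\log_+(\rho/\rho_0)\big)\zeta(y)\chi_{\{\rho<1\}}.
$$
The transform of $u+\phi$ is at most $P+D_++C\phi$. By \eqref{Wpp},
$$
-W''(u+\phi)\ge\frac{\omega^2}{\rho^2}-C\eps\frac{D_++\phi}{\rho^4}.
$$
We use this bound in $\{\rho>\rho_0\}$, where $u>0$. There we have
$$
\int\frac{\omega^2}{\rho^2}\phi^2-\int|\nabla_x\phi|^2=(\omega^2-\omega'^2)\int\frac{\phi^2}{\rho^2}\ge cC_4\eps\rho_0^4.
$$
The terms $\int|\nabla_y\phi|^2$ and $\eps\int_{\rho>\rho_0}\phi^3/\rho^4$ are at most $C\eps\rho_0^4$, with $C$ independent of $C_4$. The terms $\eps\int_{\rho>\rho_0}D_+\phi^2/\rho^4$ and $\int_{K_v}W(\phi)$ are $o(\eps\rho_0^4)$. For $C_4$ large, this contradicts \eqref{Min}.

\medskip
\textit{Step 5: Convergence.} Now $\hat\mu=\mu$. For $\kappa=\theta_*$, we have $|\Psi-1|\le C\omega(1+|\xi|)$ and $|\Psi'|\le C\omega$. So \eqref{S}, \eqref{Flux}, \eqref{UB} and \eqref{Boot} imply \eqref{Weak}. By Lemma \ref{Rate} and \eqref{UB}, $D/\mu\to-Y$ in $L^2$. Since $A$ is exponentially small, \eqref{xblock} holds, and $Y=Y_a$ as in Step 2.

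\medskip
\textit{Step 6: We have $\mu\sim\mu_*$.} Suppose that $\ell'=|\log(\mu/\mu_*)|\to\infty$, and take $\kappa=\theta_*e^{-\ell'}$. Then $\Psi'=-(2+o(1))\eps\ell'+O(\eps(1+|\xi|))$. Also $\eps\ell^3=o(\ell')$, and the negative part of $\nu_\kappa$ is at most $C\omega\kappa^2=o(\eps\ell'\mu)$.

By \eqref{Flux}, \eqref{Log} and \eqref{Boot}, the limit $\bar\nu$ of $\nu_\kappa/(2\eps\ell'\mu)$ is non-negative and satisfies $\bar\nu(b)=\E[ab]$. By \eqref{Dens}, $\bar\nu=\lambda a$ in $\{a>0\}$, with $\lambda=\frac12$ or $\lambda=\frac32$. This contradicts Lemma \ref{One}.

\medskip
\textit{Step 7: The reduced equation.} Normalize $a$ so that $D/\mu_*\to-Y_a$. Take $\kappa=\kappa_0\theta_*$ with $\kappa_0\in(0,1)$ fixed, and let $\bar\nu$ be the limit of $\nu_\kappa/(\eps\mu_*)$. Its negative part is bounded independently of $\kappa_0$, since $D\ge-P$. It is finite, by \eqref{Flux} with $Z=Y_I$. By \eqref{Dens}, it equals $G(a)-a\log(\kappa_0^2\sigma^2)$ in $\{a>0\}$. Therefore \eqref{Flux}, \eqref{Boot} and Lemma \ref{Expand} give
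$$
\E[G(a_+)b]+\E[a]\E[b]-\E[a_-b\log(\kappa_0^2\sigma^2)]+\bar\nu(b\chi_{\{a\le0\}})=0.
$$
Take $b=|y|^2$ and let $\kappa_0\to0$. The third term tends to $+\infty$ unless $a_-\equiv0$, and the last term is bounded below. Hence $a\ge0$, and $\{a\le0\}=\ker a$. This gives \eqref{Red}, and completes the proof of Proposition \ref{First}.

\section{The second blow-up}\label{STwo}

The \textbf{main result} of this section is that the cones $V_{k,j}$ are isolated, even after trivial extension.

\begin{prop}\label{Second}
If $\|v-V_{k,j}\|=o(\mu_*)$, then $v$ is a rotation of $V_{k,j}$ for small $\eps$.
\end{prop}

The difficulty lies near the spine, where the contact set of $v$ may disappear. We do not compute the flux created there. We determine only its sign and its location.

\begin{proof}
Choose coordinates so that $V=V_{k,j}$ is the closest rotation in $L^2$. Suppose that $D=v-V$ has norm $0<\mu=o(\mu_*)$. We use \eqref{Flux} with $\kappa=\theta$, and drop this subscript. Note that
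$$
\nu=\psi\chi_{K_v}+v\,\fm\ge0.
$$

\textit{Step 1: A priori bounds.} By Lemma \ref{Cacc} and homogeneity, on $B_3$,
\begin{equation}\label{Ap}
\int\varpi|\nabla D|^2+\int\frac{D^2}{\rho r}+\int_{K_V}v\le C\mu^2.
\end{equation}
If $k\ge3$, we can also test \eqref{Low} and \eqref{Up} with $\zeta^2g^p$, and use Lemma \ref{Trace} and Hardy's inequality in the same way. Finitely many applications of the Sobolev inequality then give $\|D\|_{L^p}\le C_p\mu$ for each fixed $p$.

Consequently, for all $k\ge2$, the product of $D/\mu$ with the majorant in Lemma \ref{Expand} is uniformly integrable. Also $D/\mu$ is precompact in $L^2$.

Comparison in $\mathcal N$ with the barrier of Lemma \ref{LowBar} gives $D_-\le C\mu\tilde\Gamma_{F^-}$. So $V\le C\mu\sigma^{-\alpha}F^-$ on $K_v\setminus K_V$. Put $m=(\mu/\mu_*)\sigma^{-2-\alpha}$. In each slice, $K_v$ is then contained in
$$
\{\rho\le t(1+Cm^{4/5})\}\ \text{ if }m\le1,\qquad\{\rho^2\le Cmt^2\}\ \text{ if }m\ge1,
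$$
with an additional factor $\log(2m)$ in the second set when $k=2$. Hence the integral of $\psi\chi_{K_v}$ over the slice is at most $C\eps\mu_*\sigma^k(m^{5/4}+m^{k/2}\chi_{\{k\ge3\}})$. Integrating in $y$, we get
\begin{equation}\label{N1}
\E[\psi\chi_{K_v}]=o(\eps\mu).
\end{equation}

\textit{Step 2: The remainder.} We claim that
\begin{equation}\label{N3}
\E[|\cR|\psi]\le CL^2|\nu|+o(\mu).
\end{equation}
Let $\rho_1=\sqrt\theta$ if $k\ge3$, and $\rho_1=\eps^{-5}\theta$ if $k=2$. For $\rho\ge\rho_1$, \eqref{Vest} gives $|\cR|\le CN^2+C(\theta/\rho)^{3/2}N$. By \eqref{Ap}, the integral of $\rho^2N^2$ over this region is at most $C\mu^2$ if $k\ge3$, and at most $C\eps^{-2}\mu^2$ if $k=2$. So this region contributes $o(\mu)$.

Let $k\ge3$. Then $\psi\le C\sqrt V/\rho$, and by \eqref{hdiff},
$$
|\cR|\psi\le\frac C\rho\Big(\frac{|D|}{\sqrt{V+|D|}}+|\nabla D|+\frac{|D|}\rho\Big).
$$
The bracket has norm $O(\mu)$ in $L^2(\{V>0\})$, by \eqref{Ap}, Lemma \ref{Trace} and Hardy's inequality. Since $1/\rho\in L^2$, the region $\{\rho\le\rho_1\}$ contributes $o(\mu)$ as well.

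Let $k=2$. Then $\psi\le C\omega\log(\rho/t)$. In each slice put
$$
e(y)=\int_{B_1}|\nabla D|^2+\int_{B_t}v,\qquad\lambda(y)=\log(\rho_1/t)\le C(L+|\log\sigma|),
$$
and let $A_0(y)$ be the mean of $v$ on $\partial B_t$. The mean of $|D|$ on each circle between $t$ and $\rho_1$ is at most $A_0+C\sqrt{\lambda e}$. In $\{t<\rho<2t\}$, Lemma \ref{Trace} and the Cauchy-Schwarz inequality bound the integral of $\psi|D|/(V+|D|)$ by $C\omega\sqrt e$. With \eqref{hdiff}, we obtain
$$
\int_{B_{\rho_1}}|\cR|\psi\,dx\le C\omega\lambda^2A_0+C\omega\lambda^{5/2}\sqrt e.
$$
We integrate this over $\{1<|y|<2\}$. Since $\int e\le C\mu^2/\omega$, the last term gives $o(\mu)$. Where $\sigma\ge\eps^4$, the first term gives at most $CL^2|\nu|$. Where $\sigma<\eps^4$, we use $A_0\le C\mu+C\sqrt{e|\log t|}$ and the Cauchy-Schwarz inequality, and get $o(\mu)$. This proves \eqref{N3}.

\medskip
\textit{Step 3: The limit equation.} By \eqref{Flux} with $Z=Y_I$, and \eqref{N3}, we have $|\nu|\le C\eps\mu$ and $\E[|\cR|\psi]=o(\mu)$. Then \eqref{S}, \eqref{Flux} and the bounds of Step 1 give \eqref{Weak}. So $D/\mu\to-Y$ in $L^2$, and uniformly in $\{\rho\ge L^{-3}\}$, where $\|Y\|=1$.

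After normalization, the infinitesimal rotations of $V$ converge in $L^2$ to the products $x_iy_l$ and $y'_iy''_l$. So $Y$ contains no such terms. Since $\nu$ concentrates on the axis, \eqref{Flux} with $Z=Y_0$ gives $Y_0=0$. Thus $Y=Y_a$, with $a=a'(y')+a''(y'')$.

Put $f=G'(a_j\sigma^2)$ and $\bar\nu=\lim\nu/(\frac2k\eps\mu)\ge0$. By Lemma \ref{Expand},
\begin{equation}\label{Lin}
\E[fab]+\E[a]\E[b]+\bar\nu(b)=0\quad\text{for all quadratic forms }b(y).
\end{equation}

\textit{Step 4: The measure $\bar\nu$ is supported in $\{y'=0,\ a\le0\}$.} By \eqref{N1}, we only need to consider $v\,\fm$. Let $|y_0|=1$ and $\delta=2L^{-3}$.

If $a(y_0)>0$, then $D<0$ on $\{\rho=\delta\}$ near $y_0$. By Lemma \ref{Tube} and \eqref{mtrace}, $\int v\,d\fm=\int D_+\,d\fm=o(\eps\mu)$ near $y_0$.

If $y_0'\ne0$, let $V^+$ be the translate of $V$ by $C_5(\mu/\mu_*)y_0'$. By Lemma \ref{Profile}(c), $\partial_\sigma V\le-c\mu_*$ on $\{\rho=\delta\}$ near $y_0$. So $v\le V^+$ there, if $C_5$ is large. Locally, the $L^2$ norm of $v-V^+$ is $O(\mu)$, and $V^+\le C\theta^2(\mu/\mu_*)^2$ on $\partial K_V$. Lemma \ref{Tube}, applied to $V^+$, and \eqref{mtrace} give near $y_0$
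$$
\int v\,d\fm\le C\eps\mu^2/\mu_*+o(\eps\mu)=o(\eps\mu).
$$

\textit{Step 5: The conclusion.} We have $\E[f\sigma^2]=0$ and $\sigma f_\sigma=(k-2)f+k$. Gaussian integration by parts gives
$$
\E[f]=-\frac k{j+k-2},\qquad\E[f\sigma^4]=jk.
$$
By Step 4, $\bar\nu(b)=0$ when $b$ depends only on $y'$. In \eqref{Lin}, take $b$ to be the traceless part of $a'$. Since $\E[f\sigma^4]>0$, this part vanishes. Taking $b=\sigma^2$ then gives $a'=-\E[a'']\sigma^2/(j+k)$.

Finally take $b=a''$. By Step 4, $\bar\nu(a'')\le0$. Hence
$$
\frac k{j+k-2}\,\E[(a'')^2]\le\frac k{j+k}\,\E[a'']^2.
$$
This forces $a''=0$, and so $a'=0$. This contradicts $\|Y\|=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
The flat cone is a minimizer. For $\gamma$ close to $1$, so are the radial cones in $k\ge3$ variables, by \cite[Theorem 1.1]{SY1}, and the cones $u_{k,j}$, by Theorem \ref{Main2}. Trivial extensions of minimizers are minimizers, by slicing. These cones are distinguished by their contact sets, and their number is $1+(d-2)+(d-1)(d-2)/2=d(d-1)/2$.

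Suppose that along a sequence $\gamma\nearrow1$ there were minimizing cones outside this list. This would contradict Propositions \ref{Limit}, \ref{First} and \ref{Second}.
\end{proof}

\appendix

\section{The profiles near the axis}\label{AA}

\begin{proof}[Proof of Lemma \ref{Profile}]
Write $w=r\bar w(\vartheta)$ with $\sin\vartheta=\rho/r$. Regard $\vartheta$ and $p=d\bar w/d\vartheta$ as functions of $\bar w$. With $M=(k-1)\cot\vartheta-(j-1)\tan\vartheta$, the first equation in \eqref{Boch} becomes
$$
\frac d{d\bar w}\big[\bar w^s(p^2-1)\big]=-\bar w^s\big(2Mp+(2k+2j-2+s)\bar w\big),\qquad\frac{d\vartheta}{d\bar w}=\frac1p.
$$
Integrate from $\bar w=0$, where $\sin\vartheta=\theta$ and $p=1$. The contraction principle gives a local solution that is continuous in the parameters. After dividing $\bar w$ and $\vartheta$ by $\theta$, the system converges to the one for the radial obstacle problem. This gives (a), and the bounds on $V_\theta$ and $h(V_\theta)$ for bounded $\tau$.

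Let $z=\rho/\sigma\le1$. For large $\tau$, the equation $\Delta D-\eps\cL D=\eps\cR$ for $D=-t^2\Phi$ reads
$$
\Phi''+(k-2-2\eps)\Phi'+2\eps\Phi=O\big(z^2(|\Phi|+|\Phi'|)\big)+O\big(\eps e^{-2\tau}(\Phi^2+\Phi'^2)\big).
$$
If $k=2$, the fundamental solution of the left-hand side is $e^{\eps\tau}\sin(\omega\tau)/\omega$. For admissible $\theta$, it is comparable to $\tau$, and $e^{\eps\tau}\to1$. If $k\ge3$, the solutions of the homogeneous equation are $e^{O(\eps)\tau}=1+o(1)$ and a decaying exponential.

As long as $|\Phi|+|\Phi'|\le B(1+\Theta)$, variation of parameters shows that the right-hand side changes $\Phi$ and $\Phi'$ by at most $C(Bz^2+\eps B^2)(1+\Theta)$. With the initial data from (a), this proves (b) for $z$ below a small constant, as well as (c). Gronwall's inequality extends (b) up to $z=1$.
\end{proof}

\section{Expansion of the test functions}\label{AB}

\begin{proof}[Proof of Lemma \ref{Expand}]
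For our $Z$, the functions $\nabla Z\cdot\nabla\xi$ and $Z_\rho/\rho$ are bounded. The convergence and the majorants then follow from \eqref{S}.

Let $k\ge3$. Since $\E[Y\Delta(Z\psi_\kappa)]=0$, the regular part of $\Delta(Z\psi_\kappa)$ contributes
$$
-\lim\eps^{-1}\fm_\kappa(YZ)=-\tfrac2{k-2}\E[(\kappa_0\sigma)^{k-2}ab]
$$
to $\E[Y\cS Z]$. The other terms contribute $-\E[Z\cL Y]$. Up to a constant, $\cL Y=2(Y_0-a)/\rho^2$. Since $\E[\rho^{-2}]=1/(k-2)$,
$$
-\E[Z\cL Y]=\tfrac2{k-2}\E[ab]-\tfrac2k\E[a]\E[b]-2\E[Y_0Z_0/\rho^2].
$$
The sum of the two contributions is the stated formula.

Let $k=2$. Then $\Psi\to1$ and $\Psi'/(2\eps)\to-\bar\xi$, where $\bar\xi=\xi-\log(c_*\kappa_0)+\frac12$. By \eqref{xi} and \eqref{S}, away from the axis,
$$
\cS Z=-\Delta(Z\bar\xi^2)+2(Z_\rho/\rho+Z/\rho^2-Z).
$$
We integrate against $Y$ over $\{\rho>\eta\}$, and let $\eta\to0$. The first term leaves only the boundary term
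$$
2\,\E\big[ab\big(\log\eta-\log(c_*\kappa_0\sigma)+\tfrac12\big)\big]+o(1).
$$
Define $c_1$ by $\E[\rho^{-2}\chi_{\{\rho>\eta\}}]=-\log\eta+c_1+o(1)$. Using $\E[\rho^2]=2$ and $\E[\rho^4]=8$, the second term gives
$$
2(-\log\eta+c_1-1)\E[ab]-\E[a]\E[b]-2\E[Y_0Z_0/\rho^2]+o(1).
$$
We choose $\log c_*=c_1-\frac12$. Since $G'=\log$, the sum is the stated formula.
\end{proof}

\end{document}
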